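\documentclass{amsart}
\usepackage{amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\std}{\mathrm{std}}

\title[Symplectic fillings in $\R^4$]{Symplectic fillings in $\R^4$ and the homotopy types of rationally convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact domain in $\R^4$ with symplectically convex boundary and $b_1=0$ is acyclic. In particular, a rational homology sphere of contact type in $\R^4$ is an integral homology sphere. Conversely, every finite connected $2$-complex with $b_1>0$ is homotopy equivalent to such a domain, and also to a rationally convex strictly pseudoconvex domain in $\C^2$. This determines the possible homology groups of these domains, and their homotopy types outside the acyclic case. The obstruction comes from the monopole contact invariant.
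\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main theorems}
Since the work of Kronheimer and Mrowka \cite{KM97}, Seiberg--Witten theory has been a principal source of restrictions on symplectic fillings. Their invariant of $4$-manifolds with contact boundary has a relative version, the contact class
\[
\psi(Y,\xi)\in \widehat{HM}{}^*(Y)
\]
of Kronheimer--Mrowka--Ozsv\'ath--Szab\'o \cite{KMOS07}. Iida and Taniguchi \cite{IT20} constructed a stable homotopy version of this class. By pairing it with the relative invariant of a filling, they bounded $b^+$ for certain spin fillings. As with most results of this kind, the hypotheses concern the Floer theory of the boundary, which is seldom known.

Here we study the most basic fillings, those that lie in $\R^4$, with no hypothesis on Floer homology. A \emph{domain} is a compact connected smooth submanifold of codimension zero. A domain in a symplectic $4$-manifold is \emph{$\omega$-convex} if there is a Liouville vector field, defined near the boundary, that points outwards. A space is \emph{acyclic} if its reduced integral homology vanishes.

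The same objects occur in complex analysis. A compact set $K\subset\C^n$ is \emph{rationally convex} if every point outside $K$ lies on an algebraic hypersurface that misses $K$. By the criterion of Duval--Sibony \cite{DS95} and Nemirovski \cite{N08}, a strictly pseudoconvex domain is rationally convex exactly when it has a defining function whose K\"ahler form extends to $\C^n$. Such domains give $\omega$-convex domains in $\R^{2n}$.

For $n\geq3$, Cieliebak and Eliashberg \cite{CE15} proved that a domain in $\C^n$ is isotopic to a rationally convex strictly pseudoconvex one if and only if it has no handles of index above $n$. So in those dimensions rational convexity imposes nothing on the topology beyond pseudoconvexity. For $n=2$ the known results treat particular families. Nemirovski and Siegel \cite{NS16} decided which disc bundles over surfaces occur. Mark and Tosun \cite{MT22} proved that no Brieskorn sphere, oriented as the link of a singularity, is of contact type in $\R^4$. Further results on Seifert manifolds are in \cite{ACM26,CM26}.

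Our first theorem applies to every boundary.

\begin{thm}\label{main}
Let $W\subset(\R^4,\omega_{\std})$ be an $\omega$-convex domain. If $b_1(W)=0$, then $W$ is acyclic.
\end{thm}

\begin{cor}\label{sphere}
A rational homology $3$-sphere that is a hypersurface of contact type in $(\R^4,\omega_{\std})$ is an integral homology sphere.
\end{cor}

This is a symplectic restriction, and smooth embeddability does not imply it. For instance, a neighborhood of $\R P^2\subset\R^4$ is a rational homology ball with $H_1=\Z/2$. Pseudoconvexity does not imply it either: Gompf \cite{Go13} found strictly pseudoconvex domains in $\C^2$ that are homotopy equivalent to $S^2$.

As soon as $b_1>0$, all restrictions on the homotopy type disappear.

\begin{thm}\label{classification}
Let $P$ be a finite connected $2$-complex that is not acyclic. The following are equivalent.
\begin{itemize}
\item[(i)] $P$ is homotopy equivalent to an $\omega$-convex domain in $(\R^4,\omega_{\std})$.
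\item[(ii)] $P$ is homotopy equivalent to a rationally convex strictly pseudoconvex domain in $\C^2$.
\item[(iii)] $b_1(P)>0$.
\end{itemize}
\end{thm}

A strictly pseudoconvex domain in $\C^2$ has the homotopy type of a finite $2$-complex, and the ball is acyclic. So Theorem~\ref{classification} answers the homological question completely.

\begin{cor}
Finitely generated abelian groups $A_1,A_2$ are the groups $H_1,H_2$ of a rationally convex strictly pseudoconvex domain in $\C^2$ if and only if $A_2$ is free and either $A_1$ is infinite or $A_1=A_2=0$.
\end{cor}

For example, $S^2$ and $\R P^2$ do not occur as homotopy types, while $S^1\vee P$ occurs for every finite connected $2$-complex $P$.

\subsection{Further obstructions}
Theorem~\ref{main} has a version for singular sets. Call a compact set $K\subset\C^2$ \emph{tame} if it has a neighborhood basis of domains $N$ for which $K\hookrightarrow N$ is a homotopy equivalence. Domains are tame, and so are finite connected subcomplexes of smooth triangulations \cite{Hi62}.

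\begin{thm}\label{compacta}
A tame rationally convex compact set $K\subset\C^2$ with $b_1(K)=0$ is acyclic.
\end{thm}

In particular, no piecewise linear projective plane in $\C^2$ is rationally convex, however it is locally knotted. The method also applies inside fillings of L-spaces.

\begin{thm}\label{Lspace}
Let $X$ be a Stein domain that is a rational homology ball and whose boundary is an L-space over $\Z/2$. If $W\subset\Int X$ is an $\omega$-convex domain and a rational homology ball, then $H_1(W)\to H_1(X)$ is injective.
\end{thm}

For the Stein rational ball $B_{p,q}$ with boundary $L(p^2,pq-1)$, this says that $H_1(W)$ is cyclic of order dividing $p$.

The obstruction rests on a comparison. Suppose that $W\subset B^4$ is a rational homology ball, and let $V$ be its complement. Doubling $V$ shows that \emph{every} $Spin^c$ structure on $V$ induces a nonzero map in Floer cohomology. By a theorem of Hutchings and Taubes \cite{HT13}, the sum of these maps produces the contact class of $\partial W$, which lies in a \emph{single} $Spin^c$ structure. So $V$ has only one $Spin^c$ structure. When $b_2(W)>0$, we first create torsion by contact surgery.

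Several ingredients have precedents. Pairing the contact invariant with the invariant of a smooth piece is the scheme of \cite{MR06,IT20}. We use the homology class, because the naturality statement we need is available for it. The cobordism $V$ is used to locate the contact class in \cite{MT22}. Doubling is the main device in \cite{DLVW22}. The vanishing of the maps in non-canonical $Spin^c$ structures also appears in \cite{I26}. For Theorem~\ref{classification} we change homology by sliding and deleting Weinstein handles, as is done in higher dimensions in \cite{LS23}. We are not aware of an earlier proof of Theorem~\ref{main} or of Corollary~\ref{sphere}.

\subsection{Conjecture}
We do not settle the acyclic case. It is not known whether $S^3$ is the only rational homology sphere of contact type in $\R^4$. This question is discussed in \cite{MT22} and, to our knowledge, goes back to W.~Chen. Corollary~\ref{sphere} reduces it to integral homology spheres. A positive answer would follow from the next statement, which would also complete Theorem~\ref{classification}.

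\begin{conj}
An acyclic $\omega$-convex domain in $\R^4$ is diffeomorphic to $B^4$.
\end{conj}

Our proof also says nothing about rationally convex sets that are not tame.

\subsection{Outline}
Section~\ref{prelim} states the results from Floer theory that we use. Section~\ref{gluing} proves a general obstruction for nested domains. Section~\ref{applications} deduces Theorems~\ref{main}, \ref{compacta} and \ref{Lspace}. Section~\ref{construction} constructs the domains with $b_1>0$ and proves Theorem~\ref{classification}.

\section{Preliminaries}\label{prelim}

Singular homology has integer coefficients unless we say otherwise. Floer groups have coefficients in $\F=\Z/2$. Cobordisms and closed $3$-manifolds are connected and oriented, and a cobordism from $Y_-$ to $Y_+$ has boundary $Y_+\sqcup-Y_-$.

\subsection{Cobordism maps}
Monopole Floer cohomology \cite{KM07} splits as
\[
\widehat{HM}{}^*(Y)=\bigoplus_{\s}\widehat{HM}{}^*(Y,\s).
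\]
A $Spin^c$ cobordism $(V,\ft)$ from $Y_-$ to $Y_+$ induces a map
\[
F_{V,\ft}\colon\widehat{HM}{}^*(Y_+,\ft|_{Y_+})\to\widehat{HM}{}^*(Y_-,\ft|_{Y_-}),
\]
which we extend by zero on the other summands. On a given class, only finitely many of the $F_{V,\ft}$ are nonzero. If $V_1$ goes from $Y_0$ to $Y_1$ and $V_2$ goes from $Y_1$ to $Y_2$, the composition law \cite[Section~26]{KM07} reads
\begin{equation}\label{composition}
F_{V_1,\ft_1}\circ F_{V_2,\ft_2}=\sum_{\ft|_{V_1}=\ft_1,\ \ft|_{V_2}=\ft_2}F_{V_1\cup V_2,\ft}.
\end{equation}

A rational homology sphere $Y$ is an \emph{L-space over $\F$} if $\widehat{HM}_*(Y,\s)\cong\F[U]$ for all $\s$. The sphere $S^3$ is an example.

\begin{lem}\label{iso}
Let $Y$ be an L-space over $\F$, and let $D$ be a cobordism from $Y$ to $Y$ with $b_1(D)=b_2(D)=0$. If $\fu$ is a $Spin^c$ structure on $D$ that restricts to $\s$ on both ends, then $F_{D,\fu}$ is an automorphism of $\widehat{HM}{}^*(Y,\s)$.
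\end{lem}

\begin{proof}
Since $b_1(D)=b^+(D)=0$, the induced map on $\overline{HM}_*(Y,\s)$ is an isomorphism \cite[Section~39.1]{KM07}. Its degree is $\frac14(c_1(\fu)^2-2\chi(D)-3\sigma(D))=0$. For an L-space, the natural map $\widehat{HM}_*(Y,\s)\to\overline{HM}_*(Y,\s)$ is injective, and its image consists of all elements up to a certain degree. Hence the map on $\widehat{HM}_*(Y,\s)$ is an isomorphism, and so is its dual.
\end{proof}

\subsection{The contact invariant}
A \emph{strong} cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$ is a cobordism $V$ with a symplectic form $\omega$ that has, near the boundary, a primitive restricting to positive contact forms for $\xi_\pm$. It is \emph{exact} if this primitive extends over $V$. Exact cobordisms can be composed, after rescaling and inserting a piece of a symplectization. We write $\s_\omega$ and $\s_\xi$ for the canonical $Spin^c$ structures.

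The contact class $\psi(\xi)$ lies in the summand $\widehat{HM}{}^*(Y,\s_\xi)$, and $\psi(\xi_{\std})\neq0$ on $S^3$. We need two naturality theorems.

\begin{thm}[Hutchings--Taubes {\cite[Theorem~1.9 and Remark~1.11]{HT13}}]\label{HT}
For an exact cobordism $V$ from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$,
\[
\sum_{\ft\in Spin^c(V)}F_{V,\ft}\,\psi(\xi_+)=\psi(\xi_-).
\]
\end{thm}

In \cite{HT13} this is stated for the class of the empty orbit set in embedded contact homology. That class corresponds to $\psi$ by \cite{T10}. It is essential for us that the sum runs over all $Spin^c$ structures.

\begin{thm}[Echeverria \cite{E20}]\label{Ech}
For a strong cobordism $(V,\omega)$ from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$, we have $F_{V,\s_\omega}\psi(\xi_+)=\psi(\xi_-)$.
\end{thm}

\subsection{Complements of domains}
Let $N$ be a domain with connected boundary in the interior of a closed $4$-ball $B$. Put $V_N=B\setminus\Int N$; this is a cobordism from $\partial N$ to $S^3$. Alexander duality gives
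\begin{equation}\label{alexander}
H_1(V_N)\cong H^2(N),\qquad H^2(V_N)\cong H_1(N),
\end{equation}
naturally with respect to inclusions of domains. The Mayer--Vietoris sequence in $S^4$ gives
\begin{equation}\label{MV}
H_1(\partial N)\cong H_1(N)\oplus H_1(V_N),\qquad H^2(\partial N)\cong H^2(N)\oplus H^2(V_N).
\end{equation}
We also have $H^3(N)=0$. Hence $H_3(N)=0$ and $H_2(N)$ is free.

For any compact manifold $Z$, the finite group $\Tors H^2(Z)$ is naturally the Pontryagin dual of $\Tors H_1(Z)$. So a map is injective on $\Tors H^2$ exactly when it is surjective on $\Tors H_1$, and it is zero on one exactly when it is zero on the other.

\section{Gluing result}\label{gluing}

\subsection{Counting $Spin^c$ structures}

\begin{prop}\label{count}
Let $D=A\cup_YE\cup_{Y_1}H$ be a cobordism from $S^3$ to $S^3$ with $b_1(D)=b_2(D)=0$, where
\begin{itemize}
\item $A$ is a smooth cobordism from $S^3$ to $Y$,
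\item $E$ is an exact cobordism from $(Y,\xi)$ to $(Y_1,\xi_1)$, and
\item $(H,\omega)$ is a strong cobordism from $(Y_1,\xi_1)$ to $(S^3,\xi_{\std})$.
\end{itemize}
Suppose that $H^2(D)\to H^2(Y)$ is injective, and that every $Spin^c$ structure on $D$ restricts to $\s_\omega$ on $H$. Then $H_1(D)=0$.
\end{prop}

\begin{proof}
Let $\fu$ be any $Spin^c$ structure on $D$. Theorems~\ref{HT} and \ref{Ech} and formula \eqref{composition} give
\[
F_{A,\fu|_A}\psi(\xi)=\sum_{\ft\in Spin^c(E)}F_{A,\fu|_A}F_{E,\ft}F_{H,\s_\omega}\psi(\xi_{\std})=\sum_{\fu'}F_{D,\fu'}\psi(\xi_{\std}).
\]
The last sum is over those $\fu'$ with $\fu'|_A=\fu|_A$ and $\fu'|_H=\s_\omega$. By the two hypotheses, $\fu$ is the only such structure. Lemma~\ref{iso} then shows that $F_{A,\fu|_A}\psi(\xi)\neq0$.

The map $F_{A,\fu|_A}$ vanishes outside the summand of $\fu|_Y$, so $\fu|_Y=\s_\xi$. Thus all $Spin^c$ structures on $D$ have the same restriction to $Y$. By injectivity, $H^2(D)=0$. Since $H_1(D)$ is finite, it vanishes too.
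\end{proof}

\subsection{Nested domains}

\begin{thm}\label{nested}
Let $\omega$ be a symplectic form on the closed $4$-ball $B$ that strongly fills $(S^3,\xi_{\std})$. Let $N\subset W\subset W_1\subset B$ be domains with connected boundaries, each in the interior of the next. Assume the following.
\begin{itemize}
\item[(a)] $E=W_1\setminus\Int W$ is an exact cobordism, and $H=B\setminus\Int W_1$ is a strong cobordism. They induce the same contact structure on $\partial W_1$.
\item[(b)] The inclusion $N\to W$ has a left homotopy inverse.
\item[(c)] $b_1(N)=0$, and $H_1(N)\to H_1(W_1)$ is zero.
\end{itemize}
Then $N$ is acyclic.
\end{thm}

\begin{proof}
Write $(Y,\xi)$ for the contact boundary of $W$, and put $b=b_2(N)$. By \eqref{alexander},
\[
H_1(V_N)\cong\Z^b\oplus T,\qquad T\cong H_1(N).
\]
We must show that $b=0$ and $T=0$. We do this by constructing a cobordism $D$ as in Proposition~\ref{count} with
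\begin{equation}\label{G}
H_1(D)=G:=(\Z/2)^b\oplus T.
\end{equation}

\emph{Step 1: homology.} We have $Y\subset V_W\subset V_N$ and $H=V_{W_1}\subset V_N$. We claim that
\begin{enumerate}
\item $H_1(Y)\to H_1(V_N)$ is surjective,
\item $\Tors H_1(Y)\to T$ is surjective, and
\item $\Tors H_1(H)\to T$ is zero.
\end{enumerate}

By (b), $H^2(W)\to H^2(N)$ is surjective. So $H_1(V_W)\to H_1(V_N)$ is surjective by \eqref{alexander}, and \eqref{MV} gives (1).

By (b) again, $H_1(N)\to H_1(W)$ is injective. So $H^2(V_N)\to H^2(V_W)$ is injective, and by \eqref{MV} so is $H^2(V_N)\to H^2(Y)$. This gives (2).

Finally, (c) says that $H^2(V_N)\to H^2(H)$ is zero, which gives (3).

\emph{Step 2: the double.} Let $D_0=(-V_N)\cup_{\partial N}V_N$, a cobordism from $S^3$ to $S^3$. It decomposes as
\[
D_0=A_0\cup_YE\cup H,\qquad A_0=(-V_N)\cup(W\setminus\Int N).
\]
The map $H_1(\partial N)\to H_1(V_N)$ is surjective, so the inclusion $V_N\subset D_0$ is an isomorphism on $H_1$. Also $\chi(N)=1+b$, and hence $\chi(D_0)=2\chi(V_N)=-2b$.

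\emph{Step 3: contact surgery.} Let $e_1,\dots,e_b$ be a basis of the summand $\Z^b$. By (1), lift each $e_i$ to a class $\gamma_i\in H_1(Y)$. Choose a Legendrian link $L=L_1\sqcup\dots\sqcup L_b$ in $Y$ with $[L_i]=2\gamma_i$. If $b=0$, the link is empty.

Let $(Y',\xi')$ be the result of contact $(+1)$-surgery on $L$. Legendrian surgery on a push-off cancels a contact $(+1)$-surgery \cite{DG04}. So there is an exact cobordism $U$ from $(Y',\xi')$ to $(Y,\xi)$. As a smooth cobordism from $Y$ to $Y'$, the manifold $-U$ consists of $2$-handles attached along $L$. Put
\[
A=A_0\cup_Y(-U),\qquad E'=U\cup_YE,\qquad D=A\cup_{Y'}E'\cup H.
\]
The cobordism $E'$ is exact, and $D$ is obtained from $D_0$ by surgery on the $b$ circles $L_i$. Hence \eqref{G} holds and $\chi(D)=0$. Capping off the two ends of $D$ gives a closed manifold with $b_1=0$ and $\chi=2$. Therefore $b_2(D)=0$, and $H^2(D)$ is the Pontryagin dual of $G$.

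\emph{Step 4: restriction to $H$.} The structure $\s_\omega$ on $B$ restricts to $V_N$ and doubles to a $Spin^c$ structure on $D_0$. Extend its restriction to $Y$ over the $2$-handles of $-U$, and use the same extension on $U$. This produces a $Spin^c$ structure on $D$ that restricts to $\s_\omega$ on $H$. By (3), the map $H^2(D)\to H^2(H)$ is zero. So every $Spin^c$ structure on $D$ restricts to $\s_\omega$ on $H$.

\emph{Step 5: restriction to $Y'$.} We show that $\Tors H_1(Y')\to G$ is surjective. Let $Y_L$ be the exterior of $L$, which lies in both $Y$ and $Y'$. The two resulting inclusions of $Y_L$ into $D$ are homotopic. There is an exact sequence
\[
H_2(Y)\to\Z^b\to H_1(Y_L)\to H_1(Y)\to0,
\]
whose first map records intersection numbers with the $L_i$. The classes $[L_i]$ are linearly independent over $\Q$, so this map has finite cokernel. Thus $H_1(Y_L)\to H_1(Y)$ has finite kernel.

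Suppose that $\gamma\in H_1(Y)$ has a nonzero multiple in the span of the $[L_i]$, and lift it to $\tilde\gamma\in H_1(Y_L)$. Then a nonzero multiple of $\tilde\gamma$ lies in the span of the surgery longitudes. So $\tilde\gamma$ is torsion in $H_1(Y')$, and it has the same image in $G$ as $\gamma$. This applies to each $\gamma_i$ and to each torsion class of $H_1(Y)$. By (2), the images of these classes generate $G$.

It follows that $H^2(D)\to H^2(Y')$ is injective. Proposition~\ref{count} now gives $G=0$, so $b=0$ and $H_1(N)=0$. Since $H_2(N)$ is free and $H_3(N)=0$, the domain $N$ is acyclic.
\end{proof}

\section{Applications to symplectic fillings}\label{applications}

\subsection{Fillings in $\R^4$}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\lambda$ be the primitive of $\omega_{\std}$ near $\partial W$ given by the Liouville field. The form $\lambda-\lambda_{\std}$ is closed. Since $b_1(W)=0$, the Mayer--Vietoris sequence shows that
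\[
H^1(S^4\setminus\Int W;\R)\to H^1(\partial W;\R)
\]
is surjective. So $\lambda$ extends to a primitive of $\omega_{\std}$ on $\R^4\setminus\Int W$ that equals $\lambda_{\std}$ outside a compact set.

A bounded component of $\R^4\setminus\Int W$ would have only concave boundary, and so negative volume by Stokes' theorem. Hence the complement of $W$ is connected, and therefore so is $\partial W$.

Let $W_1\subset B$ be concentric round balls, large enough that $W\subset\Int W_1$ and $\lambda=\lambda_{\std}$ near $\partial W_1$. Let $N$ be $W$ with an open collar removed. The hypotheses of Theorem~\ref{nested} hold, so $W\simeq N$ is acyclic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sphere}]
The hypersurface $Y$ bounds a domain $W$, and $b_1(W)=0$ by \eqref{MV}. Since $H^1(Y;\R)=0$, the primitive near $Y$ extends over $W$. Stokes' theorem then shows that the Liouville field points out of $W$. So $W$ is acyclic, and $H_1(Y)\cong H_1(W)\oplus H^2(W)=0$.
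\end{proof}

\subsection{Rationally convex sets}
We use the convention $d^cf=df\circ i$, so that $-dd^cf$ is a K\"ahler form when $f$ is strictly plurisubharmonic.

\begin{proof}[Proof of Theorem~\ref{compacta}]
Let $N^+$ be a domain that is a neighborhood of $K$ and is homotopy equivalent to $K$ via the inclusion. Choose a closed polydisc $\Delta$ of radius $r$ whose interior contains $N^+$.

By rational convexity and compactness, there are polynomials $q_1,\dots,q_l$ such that every $|q_j|>1$ on $K$, while $\min_j|q_j|<1$ on $\Delta\setminus\Int N^+$. Put $Q=q_1\cdots q_l$ and $M=\C^2\setminus\{Q=0\}$. Let $f_i$ run over the functions
\[
1/Q,\quad 1/q_1,\dots,1/q_l,\quad z_1/r,\quad z_2/r.
\]
They all have modulus less than $1$ on $K$. The set where they all have modulus at most $1$ lies in $\Int N^+$. For a large integer $k$ and a small $\varepsilon>0$, the function
\[
\varphi=\frac1{2k}\log\sum_i|f_i|^{2k}+\varepsilon|z|^2
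\]
is an exhausting strictly plurisubharmonic function on $M$, and
\[
K\subset\{\varphi<0\},\qquad\{\varphi\leq0\}\subset\Int N^+.
\]
Each $f_iQ$ is a polynomial, and one of them equals $1$. So $\rho=\varphi+\log|Q|$ extends to a smooth strictly plurisubharmonic function on $\C^2$. On $M$ we have $dd^c\rho=dd^c\varphi$.

Choose a regular value $c$ with $\max_K\varphi<c<0$, and let $W$ be the component of $\{\varphi\leq c\}$ that contains $K$. By tameness, choose a domain $N\subset\Int W$ that is a neighborhood of $K$ and is homotopy equivalent to $K$ via the inclusion. The composite $N\to W\to N^+$ is a homotopy equivalence, which gives hypothesis (b) of Theorem~\ref{nested}.

The group $H_1(N)$ is finite. The group $H_1(M)$ is free, with the meridians of the irreducible components of $\{Q=0\}$ as a basis. So $H_1(N)$ maps to zero in $H_1(W_1)$, where $W_1$ is the component containing $W$ of a sufficiently high regular sublevel set of $\varphi$. This gives (c).

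The Stein domains $W$ and $W_1$ have $H^3=0$, and so does $N$ by (b). By Alexander duality their complements are connected, and hence so are their boundaries.

Choose $R$ with $W_1\subset\{|z|<R\}$, and put $B=\{|z|\leq2R\}$. Let $\tilde\rho$ be the regularized maximum of $\rho$ and $a(|z|^2-2R^2)$. For large $a$, it equals $\rho$ on $\{|z|\leq R\}$, and it equals $a(|z|^2-2R^2)$ near $\partial B$. So $\omega=-dd^c\tilde\rho$ is a symplectic form on $B$ that fills $(S^3,\xi_{\std})$. On $W_1$ it has the primitive $-d^c\varphi$, which restricts to a positive contact form on the regular level sets of $\varphi$. This gives (a), and Theorem~\ref{nested} shows that $K\simeq N$ is acyclic.
\end{proof}

\subsection{Fillings of L-spaces}

\begin{proof}[Proof of Theorem~\ref{Lspace}]
Let $(Y,\xi)$ and $(Y_+,\xi_+)$ be the boundaries of $W$ and $X$. Then $V=X\setminus\Int W$ is a rational homology cobordism between rational homology spheres. It is exact because $H^1(Y;\R)=0$. Applying Theorem~\ref{HT} to the complement of a Darboux ball in $X$ shows that $\psi(\xi_+)\neq0$.

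The $Spin^c$ structures $\ft$ on $V$ with $\ft|_{Y_+}=\s_{\xi_+}$ form a torsor over
\[
H^2(V,Y_+)\cong H_2(V,Y)\cong H_2(X,W).
\]
For each such $\ft$, there is a unique $Spin^c$ structure on $(-V)\cup_YV$ that restricts to $\ft$ on both halves, because $H^1(Y)=0$. So $F_{-V,\ft}F_{V,\ft}$ is an isomorphism by \eqref{composition} and Lemma~\ref{iso}. In particular $F_{V,\ft}\psi(\xi_+)\neq0$.

Under Poincar\'e duality, restriction from $H^2(V,Y_+)$ to $H^2(Y)$ is the boundary map $H_2(V,Y)\to H_1(Y)$. Its composite with $H_1(Y)\to H_1(W)$ is the boundary map of the pair $(X,W)$. That map is injective, since the Stein rational ball $X$ has $H_2(X)=0$.

So the nonzero classes $F_{V,\ft}\psi(\xi_+)$ lie in distinct summands of $\widehat{HM}{}^*(Y)$. By Theorem~\ref{HT} their sum lies in a single summand. Hence there is only one $\ft$, and $H_2(X,W)=0$. It follows that $H_1(W)\to H_1(X)$ is injective.
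\end{proof}

\section{Domains with positive first Betti number}\label{construction}

\subsection{The complement of a hyperelliptic curve}
We first find domains with one $1$-handle and many $2$-handles.

\begin{lem}\label{curve}
For each $n\geq0$ there are an algebraic curve $C\subset\C^2$, an exhausting strictly plurisubharmonic function $\varphi$ on $M=\C^2\setminus C$, and a regular sublevel set $W_0$ of $\varphi$ with the following properties.
\begin{itemize}
\item The form $-dd^c\varphi$ is a positive constant multiple of $\omega_{\std}$.
\item The domain $W_0$ is obtained from $S^1\times B^3$ by attaching $n$ Weinstein $2$-handles along null-homotopic curves.
\end{itemize}
\end{lem}

\begin{proof}
Write $z=(x,y)$ and put
\[
p(x)=x(x-1)\cdots(x-n),\qquad Q=y^2-\delta p(x),\qquad C=\{Q=0\},
\]
where $\delta>0$ is small. The roots of $p$ are simple, so $dQ\neq0$ along $C$. Let $R=n^2+2$.

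\emph{The distance function on $C$.} We find the critical points of $|z|^2$ on $C\cap\{|z|^2\leq R+1\}$. Near $(j,0)$, for $0\leq j\leq n$, the function $y$ is a coordinate on $C$, and
\[
|z|^2=j^2+|y|^2+\frac{2j}{\delta p'(j)}\operatorname{Re}y^2+O(|y|^4).
\]
For small $\delta$ this is a nondegenerate minimum if $j=0$, and a nondegenerate saddle if $j>0$.

Where $y\neq0$, the function $x$ is a coordinate, and $|z|^2=|x|^2+\delta|p(x)|$. A critical point must satisfy $2|x|=\delta|p'(x)|$, so $|x|=O(\delta)$. But near $x=0$ both terms increase along rays from the origin. So there are no other critical points.

Fix $\delta$, choose a point $a\notin C$ close to the origin, and put $\rho=|z-a|^2$. On $C\cap\{\rho\leq R\}$, the critical points of $\rho|_C$ are one minimum and $n$ saddles. They are nondegenerate, and their values are close to $0,1,4,\dots,n^2$.

\emph{The function on the complement.} For small $\varepsilon>0$ put
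\[
\varphi=\rho-\varepsilon\log|Q|^2,\qquad W_0=\{\varphi\leq R-1\}.
\]
Then $\varphi$ is exhausting on $M$, we have $dd^c\varphi=dd^c\rho$, and $W_0\subset\{\rho<R\}$. We find the critical points of $\varphi$ in $\{\rho\leq R\}$ as $\varepsilon\to0$.

Away from $C$, the function $\varphi$ converges smoothly to $\rho$. This gives exactly one critical point, a nondegenerate minimum near $a$.

Near a point of $C$, choose holomorphic coordinates $(s,u)$ with $u=Q$. The critical point equations are
\begin{equation}\label{crit}
\partial_s\rho=0,\qquad u\,\partial_u\rho=\varepsilon.
\end{equation}
So solutions can accumulate on $C$ only at a critical point $q$ of $\rho|_C$. There $\partial_u\rho\neq0$, because $d\rho\neq0$ along $C$. The real derivative at $q$ of the left side of \eqref{crit} is block triangular. Its diagonal blocks are the Hessian of $\rho|_C$ and multiplication by $\partial_u\rho(q)$, so it is invertible. Thus \eqref{crit} has exactly one solution near $q$, and there $|u|$ is comparable to $\varepsilon$.

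At this solution the Hessian of $\rho$ is bounded. The term $-\varepsilon\log|u|^2$ contributes only to the $u$-block, with eigenvalues $\pm2\varepsilon/|u|^2$, which tend to $\pm\infty$. Taking the Schur complement of that block shows that the critical point is nondegenerate, with index one more than the index of $q$. Its critical value tends to $\rho(q)$.

Hence $W_0$ has one $0$-handle, then one $1$-handle, then $n$ $2$-handles. For small $\varepsilon$ it contains a fixed small meridian of $C$ near the origin, on which $d\arg Q$ has nonzero period. So $b_1(W_0)>0$. The attaching curves of the $2$-handles are therefore null-homologous in $S^1\times B^3$, and so null-homotopic.
\end{proof}

\subsection{Handle slides}

\begin{prop}\label{slides}
Let $P$ be a finite connected $2$-complex with $b_1(P)>0$. For a suitable $n$, the Weinstein structure on the domain $W_0$ of Lemma~\ref{curve} is homotopic to one that has a regular sublevel set $W$ homotopy equivalent to $P$.
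\end{prop}

\begin{proof}
Collapse a maximal tree of $P$, and choose a surjection $\pi_1(P)\to\Z$. After Nielsen transformations of the generators, $P$ is homotopy equivalent to the complex of a presentation
\[
\langle t,x_1,\dots,x_m\mid r_1,\dots,r_n\rangle
\]
in which $t$ maps to $1$ and each $x_i$ maps to $0$. Each $r_j$ then lies in the kernel of the homomorphism from the free group to $\Z$. So it is a product of conjugates of the $x_i^{\pm1}$.

Take $W_0$ with $n$ $2$-handles $g_1,\dots,g_n$, and call its $1$-handle $t$. We deform the Weinstein structure in three steps. Each is a Weinstein homotopy; see \cite[Chapter~12]{CE12}.

First, create $m$ cancelling pairs away from the existing handles. The $i$-th pair consists of a $1$-handle $x_i$ and a $2$-handle $h_i$ whose attaching curve represents $x_i$. The attaching curves of the $g_j$ are still null-homotopic in the union of the $0$- and $1$-handles.

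Second, slide the $g_j$ over the $h_i$. Both handle addition and handle subtraction can be performed by Legendrian isotopy \cite{DG09}. Before a slide, we may push a finger of the attaching curve of $g_j$ along a path in any homotopy class, avoiding the other attaching curves. This is a Legendrian isotopy, made of Reidemeister moves and passages of a cusp through a $1$-handle \cite{Go98}. So one slide multiplies the class of $g_j$ by any prescribed conjugate of $x_i^{\pm1}$, and it leaves the other attaching curves unchanged. After finitely many slides, each $g_j$ is attached along a curve representing $r_j$.

Third, reorder the critical values so that the $h_i$ come last. The sublevel set $W$ just below them consists of the $0$-handle, the $1$-handles and the $g_j$. It is homotopy equivalent to $P$.
\end{proof}

\subsection{Proof of Theorem~\ref{classification}}
The implication (i)$\Rightarrow$(iii) is Theorem~\ref{main}. The implication (ii)$\Rightarrow$(iii) is Theorem~\ref{compacta}, since domains are tame. Now assume (iii), and let $W\subset W_0\subset M$ be as in Proposition~\ref{slides}.

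\emph{Proof of} (i). Homotopic Weinstein domains have exact symplectomorphic completions \cite[Proposition~11.8]{CE12}. So $W$ embeds symplectically in the completion of the original structure on $W_0$. The backward Liouville flow moves its image into $W_0$ and multiplies the symplectic form by a constant. The symplectic form on $W_0\subset\R^4$ is a constant multiple of $\omega_{\std}$. So the image of $W$ is an $\omega$-convex domain in $(\R^4,\omega_{\std})$.

\emph{Proof of} (ii). We use the Stein deformation theorem of Cieliebak and Eliashberg \cite[Chapter~15]{CE12}, which holds in every dimension. It concerns a Weinstein homotopy on a Stein domain that starts at the structure defined by a strictly plurisubharmonic function. After a diffeomorphism of the domain and a reparametrization of the values, the final function of the homotopy is strictly plurisubharmonic for the \emph{original} complex structure.

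So $W_0$ carries a strictly plurisubharmonic function that is constant and maximal on $\partial W_0$ and has a regular sublevel set $W'$ diffeomorphic to $W$. The domain $W'$ is strictly pseudoconvex. It is holomorphically convex in $\Int W_0$, and $\Int W_0$ is Runge in $M$ \cite[Section~5.2]{Ho90}. Hence $W'$ is holomorphically convex in $M$.

The map $z\mapsto(z,1/Q(z))$ embeds $M$ as a closed submanifold of $\C^3$. So the functions $f/Q^k$, with $f$ a polynomial, are dense in the holomorphic functions on $M$. For $z_0\in M\setminus W'$, there is therefore such a function $g$ with $|g(z_0)|>\max_{W'}|g|$. The numerator of $g-g(z_0)$ defines an algebraic curve through $z_0$ that misses $W'$. For $z_0\in C$, the curve $C$ itself does this. So $W'$ is rationally convex, and $W'\simeq P$. \qed

\begin{thebibliography}{DLVW22}

\bibitem[ACM26]{ACM26} A.~Alfieri, A.~Cavallo and I.~Matkovi\v c, \emph{Brieskorn spheres and rational homology ball symplectic fillings}, arXiv:2605.13812.

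\bibitem[CM26]{CM26} A.~Cavallo and I.~Matkovi\v c, \emph{Fillable structures on negative-definite Seifert fibred spaces}, arXiv:2604.28174.

\bibitem[CE12]{CE12} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem[CE15]{CE15} K.~Cieliebak and Y.~Eliashberg, \emph{The topology of rationally and polynomially convex domains}, Invent. Math. 199 (2015).

\bibitem[DLVW22]{DLVW22} A.~Daemi, T.~Lidman, D.~S.~Vela-Vick and C.-M.~M.~Wong, \emph{Ribbon homology cobordisms}, Adv. Math. 408 (2022).

\bibitem[DG04]{DG04} F.~Ding and H.~Geiges, \emph{A Legendrian surgery presentation of contact $3$-manifolds}, Math. Proc. Cambridge Philos. Soc. 136 (2004).

\bibitem[DG09]{DG09} F.~Ding and H.~Geiges, \emph{Handle moves in contact surgery diagrams}, J. Topol. 2 (2009).

\bibitem[DS95]{DS95} J.~Duval and N.~Sibony, \emph{Polynomial convexity, rational convexity, and currents}, Duke Math. J. 79 (1995).

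\bibitem[E20]{E20} M.~Echeverria, \emph{Naturality of the contact invariant in monopole Floer homology under strong symplectic cobordisms}, Algebr. Geom. Topol. 20 (2020).

\bibitem[Go98]{Go98} R.~Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).

\bibitem[Go13]{Go13} R.~Gompf, \emph{Smooth embeddings with Stein surface images}, J. Topol. 6 (2013).

\bibitem[Hi62]{Hi62} M.~Hirsch, \emph{Smooth regular neighborhoods}, Ann. of Math. 76 (1962).

\bibitem[H\"o90]{Ho90} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem[HT13]{HT13} M.~Hutchings and C.~H.~Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions, II}, Geom. Topol. 17 (2013).

\bibitem[I26]{I26} N.~Iida, \emph{The three-dimensional symplectization question for small Seifert L-spaces and further classes}, arXiv:2609.29534.

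\bibitem[IT20]{IT20} N.~Iida and M.~Taniguchi, \emph{Seiberg--Witten Floer homotopy contact invariant}, arXiv preprint, 2020.

\bibitem[KM97]{KM97} P.~Kronheimer and T.~Mrowka, \emph{Monopoles and contact structures}, Invent. Math. 130 (1997).

\bibitem[KM07]{KM07} P.~Kronheimer and T.~Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem[KMOS07]{KMOS07} P.~Kronheimer, T.~Mrowka, P.~Ozsv\'ath and Z.~Szab\'o, \emph{Monopoles and lens space surgeries}, Ann. of Math. 165 (2007).

\bibitem[LS23]{LS23} O.~Lazarev and Z.~Sylvan, \emph{Prime-localized Weinstein subdomains}, Geom. Topol. 27 (2023).

\bibitem[MT22]{MT22} T.~Mark and B.~Tosun, \emph{On contact type hypersurfaces in $4$-space}, Invent. Math. 228 (2022).

\bibitem[MR06]{MR06} T.~Mrowka and Y.~Rollin, \emph{Legendrian knots and monopoles}, Algebr. Geom. Topol. 6 (2006).

\bibitem[N08]{N08} S.~Nemirovski, \emph{Finite unions of balls in $\C^n$ are rationally convex}, Russian Math. Surveys 63 (2008).

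\bibitem[NS16]{NS16} S.~Nemirovski and K.~Siegel, \emph{Rationally convex domains and singular Lagrangian surfaces in $\C^2$}, Invent. Math. 203 (2016).

\bibitem[T10]{T10} C.~H.~Taubes, \emph{Embedded contact homology and Seiberg--Witten Floer cohomology V}, Geom. Topol. 14 (2010).

\end{thebibliography}

\end{document}
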